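# Finite energy suffices for uniqueness in the homogeneous Boltzmann and Landau equations with hard potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially homogeneous Boltzmann equation with hard potentials and without angular cutoff has a unique energy-conserving solution for every initial probability measure of finite energy. The result covers the full range $0<\nu<2$ of angular singularities. The flow is Lipschitz for a norm that metrizes quadratic Wasserstein convergence, with a constant depending on the data only through their energy. We also prove finite-energy uniqueness and stability for the Landau equation with hard potentials, the endpoint left open by Fournier and Heydecker.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $m_k(f)=\int\langle v\rangle^k\,df$. Let $\mathcal P_2$ be the set of probability measures on $\mathbb R^d$ with $m_2<\infty$.

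For $z=v-v_*\ne0$ and a deflection angle $\theta\in(0,\pi/2]$, put $x=|z|$, $s=\sin(\theta/2)$ and $c=\cos(\theta/2)$. Let $\Gamma$ be uniform on the sphere of radius $x$ in $z^\perp$, and write $\mathbb E$ for the average over $\Gamma$. The post-collisional velocities are
$$v'=v+a,\qquad v_*'=v_*-a,\qquad a=-s^2z+sc\,\Gamma .$$
With $\Delta\varphi=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)$, define
$$A\varphi(v,v_*)=x^\gamma\int_0^{\pi/2}\mathbb E[\Delta\varphi]\,\beta(\theta)\,d\theta,\qquad A\varphi(v,v)=0 .$$
This function is symmetric in $(v,v_*)$. It corresponds to the symmetrized collision kernel $|z|^\gamma\mathsf b(\cos\theta)$, with $\beta=|\mathbb S^{d-2}|\,\mathsf b(\cos\theta)\sin^{d-2}\theta$. Put $H(\theta)=\int_\theta^{\pi/2}\beta$.

**Assumption (B).** We have $0<\gamma\le2$. The Borel function $\beta\ge0$ is not a.e. zero, and $\int\theta^\alpha\beta<\infty$ for some $\alpha\in[1,2)$. If $\alpha>1$, we also require that, for some $\theta_0>0$, $\beta>0$ on $(0,\theta_0)$ and $\int_0^{\theta_0}H^2/\beta<\infty$.

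The case $\alpha=1$ includes hard spheres and all inverse-power hard potentials in $\mathbb R^3$. Assumption (B) also holds whenever $\beta$ is integrable away from $0$ and $\beta\asymp\theta^{-1-\nu}$ near $0$, for any $\nu\in(0,2)$. Indeed, $H^2/\beta\lesssim\theta^{1-\nu}$ in that case.

A **weak solution** is a family $(f_t)_{t\ge0}\subset\mathcal P_2$ with $m_2(f_t)\le m_2(f_0)$ such that, for all $\varphi\in C_c^2$ and $t\geq 0$,
$$\int\varphi\,df_t=\int\varphi\,df_0+\frac12\int_0^t\Big(\iint A\varphi\,df_u\,df_u\Big)du. \tag{1}$$
The inner integral must converge absolutely for a.e. $u$ and be locally integrable on $[0,\infty)$. Such a family is weakly continuous in time. An energy condition is necessary, because solutions with increasing energy exist [18, 13].

### 1.2 Previous results

With angular cutoff, finite-energy uniqueness is due to Mischler and Wennberg [14]. Lu and Mouhot [12] extended it to measures, with a modulus of continuity that depends on the tail of the datum. For Maxwell molecules ($\gamma=0$) without cutoff, it is due to Toscani and Villani [17], following Tanaka [16].

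For hard potentials without cutoff, existence in $\mathcal P_2$ is known [12], but uniqueness has required more.

* For $\nu<1$, Desvillettes and Mouhot [3] assume weighted $W^{1,1}$ regularity, and Fournier and Mouhot [8] assume an exponential moment.
* To my knowledge, the best result for measures is Heydecker's [10]. It assumes $\nu<1$, $\gamma\le1$, and a finite moment of sufficiently large order, depending on the kernel.
* For $\nu\ge1$, Fournier and Guérin [5] treat regularized hard potentials, and He [9] treats data in weighted Sobolev spaces.

For the Landau equation with hard potentials, uniqueness was proved for weighted $L^2$ data by Desvillettes and Villani [4], and under an exponential moment by Fournier and Guillin [6]. Fournier and Heydecker [7] reduced the assumption to a moment of some order greater than $2$. They proved existence in $\mathcal P_2$ and explicitly left uniqueness there open.

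### 1.3 New results

For $q>0$ and a signed measure $\mu$, set
$$\|\mu\|_q=\sup\Big\{\int\varphi\,d\mu:\ \varphi\in C^2,\ |\varphi(v)|\le\langle v\rangle^2,\ |\nabla^2\varphi(v)|\le\langle v\rangle^q\Big\},$$
where Hessians carry the operator norm.

**Theorem 1 (Boltzmann).** *Assume (B). Every $f_0\in\mathcal P_2$ is the initial value of exactly one weak solution, and this solution conserves energy. If $0<q<2-\alpha$, any two weak solutions with $m_2(f_0),m_2(g_0)\le\mathcal E$ satisfy*
$$\|f_t-g_t\|_q\le e^{C(1+t)}\|f_0-g_0\|_q\qquad(t\ge0),$$
*where $C$ depends only on $d,\gamma,\beta,\alpha,q,\mathcal E$.*

The norm $\|\cdot\|_q$ metrizes $W_2$-convergence on $\mathcal P_2$ (Section 2). The equation therefore defines a continuous semigroup on $(\mathcal P_2,W_2)$.

For the Landau equation, take $d=3$, $b(z)=-2|z|^\gamma z$ and $\sigma(z)=|z|^{1+\gamma/2}\Pi_{z^\perp}$, where $\Pi_{z^\perp}$ is the orthogonal projection onto $z^\perp$. As in [7, Definition 1], a weak solution satisfies $m_2(f_t)\le m_2(f_0)$, $m_{2+\gamma}(f_\cdot)\in L^1_{\rm loc}([0,\infty))$, and
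$$\int\varphi\,d(f_t-f_0)=\int_0^t\!\!\iint\Big[b(z)\cdot\nabla\varphi(v)+\tfrac12\sigma(z)^2:\nabla^2\varphi(v)\Big]df_u\,df_u\,du\qquad(\varphi\in C_b^2). \tag{2}$$
Let $\mathcal T(f,g)$ be the infimum over couplings of the mean of $(1+|v|^2+|\tilde v|^2)\frac{|v-\tilde v|^2}{1+|v-\tilde v|^2}$. This is the cost $\mathcal T_2$ of [7].

**Theorem 2 (Landau).** *Let $0<\gamma\le1$. Every $f_0\in\mathcal P_2(\mathbb R^3)$ is the initial value of exactly one weak solution of (2). If $m_2(f_0),m_2(g_0)\le\mathcal E$, then*
$$\mathcal T(f_t,g_t)\le e^{C(1+t)}\,\mathcal T(f_0,g_0),\qquad C=C(\gamma,\mathcal E).$$

### 1.4 Method

Parts of our argument resemble the way Chen, dos Reis and Stockinger [2] treat McKean–Vlasov equations with super-linear convolution kernels, a structure that the Landau equation shares. Oddness of the drift kernel lets them estimate the two interacting partners together. A joint monotonicity inequality makes the drift absorb the noise, and a one-sided condition controls the remainder created by a polynomial weight. For time discretization they separate stability from consistency, as in [1], so that high moments are needed only for exact solutions.

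Their theorems do not apply here, but these features have analogues. The jump $a$ is odd in law as a function of $z$. Joint monotonicity appears as (10) and (21), and the weighted pair estimate as (17).

The main point is to give test functions two bounds of different homogeneity. The bound on $\varphi$ has the scaling of the conserved energy. The bound on $\nabla^2\varphi$ has the scaling of a moment of order $2+q$, so it is strictly dissipated. The gap between the two makes derivatives of the collision rate lower-order terms.

We also use Tanaka's alignment of collision parameters [16], the dual linearized equation [11, 15], and an infinitesimal form of the exchange of collision rate for angle in [5]. The use of a Povzner weight in a stability estimate comes from [10, 7]. Our norm is a weighted variant of Zolotarev's metric.

## 2. Preliminaries

In Sections 2–5, fix $q\in(0,2-\alpha)$ and put $p=\alpha+q$. Thus $q<1\le\alpha<p<2$. Positive constants $C,\kappa$ may change from line to line and depend only on the parameters in Theorem 1.

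Write $r=\langle v\rangle$, $r_*=\langle v_*\rangle$ and $R=\max(r,r_*)$. We have $\mathbb Ea=-s^2z$, $|a|=sx$, $|v'-v_*|=cx$ and $|x-r|\le r_*$. Consequently,
$$|\langle v'\rangle-cr|\le2r_*,\qquad|\langle v_*'\rangle-sr|\le2r_* . \tag{3}$$
Taylor's formula gives
$$|\mathbb E\Delta\varphi|\le2s^2x^2\sup\{|\nabla^2\varphi(u)|:\ |u|^2\le|v|^2+|v_*|^2\}. \tag{4}$$

Define
$$W=2\langle\cdot\rangle^2-\langle\cdot\rangle^p,\qquad w=\langle\cdot\rangle^q,\qquad\mathcal B=\{\varphi\in C^2:\ |\varphi|\le W,\ |\nabla^2\varphi|\le w\},$$
and $\|\mu\|_{\mathcal B}=\sup_{\varphi\in\mathcal B}\int\varphi\,d\mu$. Then $\|\mu\|_q\le\|\mu\|_{\mathcal B}\le2\|\mu\|_q$. Taylor's formula with step length $r^{1-q/2}$ gives
$$|\nabla\varphi(v)|\le Cr^{1+q/2}\qquad(\varphi\in\mathcal B). \tag{5}$$

We use a standard consequence of the Arzelà–Ascoli theorem.

**(U)** Let probability measures $\mu_j$ converge weakly to $\mu$. Let $\mathcal F$ be a locally equicontinuous family, dominated by a continuous function that is uniformly integrable for $(\mu_j)$. Then $\sup_{\phi\in\mathcal F}|\int\phi\,d(\mu_j-\mu)|\to0$.

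By (U), weak convergence together with convergence of $m_2$ implies convergence in $\|\cdot\|_q$. The converse follows by testing against $C_c^2$ and $\langle v\rangle^2/2$. Hence the norm metrizes $W_2$-convergence.

## 3. Moments of an arbitrary weak solution

Moment production is classical for suitably constructed solutions [12]. We need it for every solution of (1), so we prove it using only compactly supported test functions.

**Proposition 3.** *A weak solution with $m_2(f_0)\le\mathcal E$ conserves energy and satisfies*
$$\int_0^tm_{p+\gamma}(f_u)\,du\le C(1+t),\qquad m_3(f_\cdot)\in L^\infty_{\rm loc}((0,\infty)),\qquad m_{3+\gamma}(f_\cdot)\in L^1_{\rm loc}((0,\infty)).$$

*Proof.* Put $\chi(y)=(1-y)_+^3$ and
$$\Psi_L(v)=L^2\chi(|v|^2/L^2)-L^2+3|v|^2 .$$
This function lies between $2$ and $3$ times $\min(|v|^2,|v|^4/L^2)$.

*Step 1: one collision.* Let $y=|v|^2\ge y_*=|v_*|^2$ and $\bar y=\min(1,y)$. We claim that
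$$|\mathbb E\Delta\Psi_1|\le C\bar y\min(1,s^2y),\qquad \mathbb E\Delta\Psi_1\le-\tfrac1{20}\bar y\min(1,s^2y)\ \text{ if }y_*\le10^{-4}\bar y. \tag{6}$$
The first bound follows from (4), from $|\nabla^2\Psi_1(u)|\le C\min(1,|u|^2)$, and from $|\Delta\Psi_1|=|\Delta\chi(|\cdot|^2)|\le2$.

For the second, suppose first that $s^2y>4$. Then $|v|,|v'|,|v_*'|>1$, so $\Delta\Psi_1=-\chi(y_*)\le-1/2$.

Now let $s^2y\le4$. Put $\eta=s^2(y-y_*)$ and $Y=2sc\,v_*\cdot\Gamma$. Then
$$|v'|^2=y-\eta+Y,\qquad|v_*'|^2=y_*+\eta-Y,\qquad\mathbb EY=0,\qquad Y^2\le16s^2yy_* .$$
Since $0\le\chi''\le6$ on $[0,\infty)$,
$$\mathbb E\Delta\Psi_1\le-\int_0^\eta[\chi'(y-u)-\chi'(y_*+u)]\,du+96s^2yy_* .$$
The integrand is nonnegative because $\eta\le(y-y_*)/2$. For $u\le\bar y/8$ it is at least $\int_{\bar y/4}^{\bar y/2}\chi''\ge3\bar y/4$. Also $\min(\eta,\bar y/8)\ge\frac18\min(1,s^2y)$. The right side is therefore at most $(-\frac3{32}+0.0384)\,\bar y\min(1,s^2y)$, which proves (6).

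*Step 2: integration over pairs.* Set
$$T_L(v)=|v|^\gamma\min(L^2,|v|^2)\int\min(1,s^2|v|^2/L^2)\,\beta\,d\theta .$$
Rescaling (6) gives $A\Psi_L\le CT_L(v)$ for $|v_*|\le|v|$, and $A\Psi_L\le-\kappa T_L(v)$ for $|v_*|\le10^{-2}\min(L,|v|)$.

Suppose that $m_2(f)\le\mathcal E$ and $A\Psi_L\in L^1(f\otimes f)$. By symmetry we may integrate over $|v_*|\le|v|$, giving weight $1/2$ to ties. This yields
$$\frac12\iint A\Psi_L\,df\,df\le\int T_L(v)\Big[-\kappa+Cf\big(|v_*|>10^{-2}\min(L,|v|)\big)\Big]f(dv).$$
By Chebyshev's inequality there is $L_0\geq1$, depending only on our parameters, such that the bracket is at most $-\kappa/2$ when $L,|v|\ge L_0$. Moreover $T_L\le CL^{-2}$ for $|v|\le L_0$, and $T_L\ge\kappa L^{2+\gamma}$ for $|v|\ge L$.

Apply (1) to $L^2\chi(|v|^2/L^2)$, whose image under $A$ is $A\Psi_L$. For $L\ge L_0$ and $0\le t_0\le t$ we obtain
$$\int\Psi_L\,df_t+\kappa L^{2+\gamma}\!\int_{t_0}^t\!f_u(|v|\ge L)\,du\le\int\Psi_L\,df_{t_0}+3\big(m_2(f_t)-m_2(f_{t_0})\big)+\frac{C(t-t_0)}{L^2}. \tag{7}$$
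Taking $t_0=0$ and $L\to\infty$ gives $m_2(f_t)\ge m_2(f_0)$. Thus energy is conserved, and the energy term in (7) vanishes.

*Step 3: integration over scales.* Multiply (7) by $L^{k-3}$ and integrate over $L\ge L_0$. Constants may now depend on $k$.

For $0<k<2$ we have $\int_{L_0}^\infty\Psi_LL^{k-3}dL\le C|v|^2$. Hence
$$\int_0^tm_{k+\gamma}(f_u)\,du\le C(1+t).$$
The choice $k=p$ gives the first moment bound. Taking $k$ near $2$ shows that some moment of order greater than $2$ is finite at almost every time.

For $2<k\le3$, the function $1+\int_{L_0}^\infty\Psi_LL^{k-3}dL$ is comparable to $\langle v\rangle^k$. Hence
$$m_k(f_t)+\int_{t_0}^tm_{k+\gamma}(f_u)\,du\le C\big(m_k(f_{t_0})+t-t_0\big).$$
If $m_k$ is finite a.e., then so is $m_{k+\gamma}$. After finitely many iterations we may take $k=3$ with $t_0>0$ arbitrarily small. ∎

## 4. Stability of one Euler step

For $n\ge1$, let $A_n$ be the operator $A$ with $x^\gamma$ and $\beta$ replaced by
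$$\lambda_n(x)=\frac{x^\gamma}{1+x^\gamma/n},\qquad\beta_n=\frac{\beta}{(1+H/n)^2}.$$
These increase to $x^\gamma$ and $\beta$. We have
$$\lambda_n\le n,\qquad0\le x\lambda_n'\le2\lambda_n,\qquad|x^2\lambda_n''|\le C\lambda_n,\qquad\lambda_n(2x)\le4\lambda_n(x).$$
The angular truncation is chosen so that
$$H_n(\theta):=\int_\theta^{\pi/2}\beta_n=\frac H{1+H/n}\le n,\qquad\frac{H_n^2}{\beta_n}=\frac{H^2}\beta\quad\text{where }\beta>0. \tag{8}$$
**Unless marked otherwise, constants in this section are independent of $n$.**

**Proposition 4.** *Let $h$ be a probability measure with $m_2(h)\le\mathcal E$ and $m_{3+\gamma}(h)<\infty$. Define*
$$\Lambda\varphi(v)=\int\big[A_n\varphi(v,v_*)-A_n\varphi(0,v_*)\big]\,h(dv_*).$$
*For $\varphi\in\mathcal B$ and $0<\varepsilon\le n^{-2}$,*
$$\varphi+\varepsilon\Lambda\varphi\in\big(1+C\varepsilon\,m_{p+\gamma}(h)\big)\,\mathcal B .$$

We first differentiate a collision, and then treat the two constraints defining $\mathcal B$.

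### 4.1 Differentiating a collision

Fix $\varphi\in\mathcal B$, $v\ne v_*$ and a unit vector $e$. Replace $v$ by $v+\tau e$.

Choose a two-dimensional subspace containing $z$ and $e$, and let $O$ be the rotation by $\pi/2$ in it. Write $\Gamma=\xi_1Oz+x\xi_2$, with $\xi_2$ orthogonal to that subspace, so that $\xi_1^2+|\xi_2|^2=1$. Then
$$\Gamma(\tau)=\xi_1O(z+\tau e)+|z+\tau e|\,\xi_2$$
has the law required for the relative velocity $z+\tau e$.

Subscripts $\tau,\theta$ denote derivatives, evaluated at $\tau=0$. The vectors $\Gamma_\tau$ and $\Gamma_{\tau\tau}$ are centered, with $|\Gamma_\tau|\le1$ and $|\Gamma_{\tau\tau}|\le1/x$. Therefore
$$\begin{aligned}
&|a_\tau|\le2s,&&|a_{\tau\tau}|\le s/x,&&|a_\theta|=x/2,&&|a_{\tau\theta}|\le1,\\
&\mathbb Ea_\tau=-s^2e,&&\mathbb Ea_{\tau\tau}=0,&&\mathbb Ea_\theta=-sc\,z,&&\mathbb Ea_{\tau\theta}=-sc\,e .
\end{aligned} \tag{9}$$
Since $a_\tau=-s^2e+sc\,\Gamma_\tau$, we also have
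$$\mathbb E|e+a_\tau|^2\le c^2,\qquad\mathbb E|a_\tau|^2\le s^2 . \tag{10}$$
Their sum is the joint monotonicity inequality $e\cdot\mathbb Ea_\tau+\mathbb E|a_\tau|^2\le0$.

Put
$$J=\mathbb E\Delta\varphi,\qquad G=\nabla\varphi(v')-\nabla\varphi(v_*'),\qquad S=\nabla^2\varphi(v'),\qquad S_*=\nabla^2\varphi(v_*'),$$
and write $S[u]=S(u,u)$. Then
$$\begin{aligned}
J_\tau&=\mathbb E\big[(\nabla\varphi(v')-\nabla\varphi(v))\cdot e+G\cdot a_\tau\big],\\
J_{\tau\tau}&=\mathbb E\big[S[e+a_\tau]+S_*[a_\tau]+G\cdot a_{\tau\tau}\big]-\partial_e^2\varphi(v),\\
J_{\tau\theta}&=\mathbb E\big[S(e+a_\tau,a_\theta)+S_*(a_\tau,a_\theta)+G\cdot a_{\tau\theta}\big].
\end{aligned} \tag{11}$$
The deterministic vector $G_0=\nabla\varphi(v)-\nabla\varphi(v_*)$ satisfies $|G_0|\le CR^qx$ and $|G-G_0|\le CR^qsx$. Together with (4), (5) and (9), this gives
$$\begin{aligned}
|J|&\le C\min(R^qs^2x^2,\,R^2),&|J_\tau|&\le C\min(R^qsx,\,R^{1+q/2}),\\
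|\mathbb E[G\cdot a_{\tau\tau}]|&\le C\min(R^qs^2,\,R^{1+q/2}/x),\quad&|\mathbb E[G\cdot a_{\tau\theta}]|&\le CR^qsx .
\end{aligned} \tag{12}$$

Local smooth frames of $z^\perp$ show that $A_n\varphi(\cdot,v_*)$ is $C^2$ away from $v_*$. By (11) and (12),
$$|\nabla_v^jA_n\varphi|\le Cn\,\lambda_n(x)R^qx^{2-j},\qquad j=0,1,2. \tag{13}$$
So it is $C^2$ at $v_*$ as well, with vanishing derivatives there. It also follows that $\Lambda\varphi\in C^2$ and that we may differentiate under its integral.

### 4.2 The Hessian constraint

**Lemma 5.** *For $\varphi\in\mathcal B$, $|e|=1$ and all $v,v_*$,*
$$\partial_e^2A_n\varphi(v,v_*)\le n^2\big(w(v)-\partial_e^2\varphi(v)\big)+Cr_*^{\alpha+\gamma}.$$

*Proof.* We may assume $v\ne v_*$. Put $D=w(v)-\partial_e^2\varphi(v)\ge0$ and
$$P=\mathbb E\big[w(v')|e+a_\tau|^2+w(v_*')|a_\tau|^2\big]-w(v).$$

*Step 1: completing a square.* For $k\in\mathbb R$, let $u=a_\tau+ka_\theta/x$. By (11),
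$$J_{\tau\tau}+\frac{2k}xJ_{\tau\theta}=\mathbb E\Big[S[e+u]+S_*[u]-\frac{k^2}{x^2}(S+S_*)[a_\theta]+G\cdot\Big(a_{\tau\tau}+\frac{2k}xa_{\tau\theta}\Big)\Big]-\partial_e^2\varphi(v).$$
Use $S[e+u]\le w(v')|e+u|^2$ and $S_*[u]\le w(v_*')|u|^2$, and expand the squares. By (9) and (12), every term containing $k$ is $O(R^q(k^2+|k|s))$, except for $\frac{2k}x\mathbb E[w(v')\,e\cdot a_\theta]$. In that term, write $w(v')=w(v)+(w(v')-w(v))$ and use $|\mathbb Ea_\theta|\le sx$. We obtain
$$J_{\tau\tau}+\frac{2k}xJ_{\tau\theta}\le D+P+\mathbb E[G\cdot a_{\tau\tau}]+|k|\,\mathbb E|w(v')-w(v)|+CR^q(k^2+|k|s). \tag{14}$$

*Step 2: differentiating the rate.* With $\lambda=\lambda_n(|z+\tau e|)$,
$$\partial_e^2A_n\varphi=\int\big(\lambda J_{\tau\tau}+2\lambda_\tau J_\tau+\lambda_{\tau\tau}J\big)\beta_n\,d\theta,\qquad|\lambda_\tau|\le\frac{2\lambda}x,\quad|\lambda_{\tau\tau}|\le\frac{C\lambda}{x^2}.$$
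If $\alpha=1$, set $\delta=0$. Otherwise let $\delta\in(0,\theta_0)$, to be chosen below. In both cases $\int_\delta^{\pi/2}s\beta<\infty$.

Since $J_\tau=0$ at $\theta=0$, Fubini's theorem gives
$$\int_0^\delta J_\tau\,\beta_n\,d\theta=\int_0^\delta J_{\tau\theta}\,\big(H_n(\theta)-H_n(\delta)\big)\,d\theta .$$
Accordingly, define
$$k(\theta)=\frac{x\lambda_\tau}\lambda\,\frac{H_n(\theta)-H_n(\delta)}{\beta_n(\theta)}\quad(\theta<\delta),\qquad k(\theta)=0\quad(\theta\ge\delta).$$
By (8),
$$\int(k^2+|k|s)\beta_n\le CI(\delta),\qquad I(\delta):=\int_0^\delta\Big(\frac{H^2}\beta+s^2\beta\Big).$$
Here $I(0)=0$, and in the case $\alpha>1$ we have $I(\delta)\to0$ as $\delta\to0$. Inequality (14) now yields
$$\lambda^{-1}\partial_e^2A_n\varphi\le nD+\int(P+Z)\,\beta_n\,d\theta, \tag{15}$$
where
$$Z=|\mathbb E[G\cdot a_{\tau\tau}]|+\frac{C|J|}{x^2}+\frac{C|J_\tau|}x\mathbf 1_{\theta\ge\delta}+|k|\,\mathbb E|w(v')-w(v)|+CR^q(k^2+|k|s).$$
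We will also use the identity
$$P=\mathbb E\big[(w(v')-w(v))(1+2e\cdot a_\tau)\big]-2s^2w(v)+\mathbb E\big[(w(v')+w(v_*'))|a_\tau|^2\big]. \tag{16}$$

*Step 3: the region $r\ge Mr_*$, where $M\ge10$.* Constants in this step do not depend on $M$ or $\delta$.

Here $0.9r\le x\le1.1r$, and $\langle\cdot\rangle\ge r-sx\ge r/5$ on the segment $[v,v']$. Hence
$$|w(v')-w(v)|\le Cr^qs,\qquad|\mathbb Ew(v')-w(v)|\le Cr^qs^2,$$
and (16) gives $P\le Cr^qs^2$. On the other hand, (3), (10) and $q<1$ give
$$P\le(c^qr^q+2r_*^q)c^2+(s^qr^q+2r_*^q)s^2-r^q=-\ell r^q+2r_*^q,$$
where $\ell=1-c^{2+q}-s^{2+q}$ satisfies $0<\ell\le Cs^2$. Combining the two bounds,
$$P\le r^q\big[-\ell+C\min(s^2,M^{-q})\big]. \tag{17}$$
Since $r\ge M$, the estimates (12) give
$$Z\le Cr^q\big[\min(s^2+s\mathbf 1_{\theta\ge\delta},\,M^{-q/2})+k^2+|k|s\big].$$
Using $\beta_1\le\beta_n\le\beta$, we conclude that
$$r^{-q}\int(P+Z)\beta_n\le-\int\ell\beta_1+CI(\delta)+C\int\min(s^2+s\mathbf 1_{\theta\ge\delta},\,M^{-q/2})\,\beta .$$
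The first term is strictly negative. If $\alpha>1$, fix $\delta$ so small that $CI(\delta)\le\frac12\int\ell\beta_1$. The last integral tends to zero as $M\to\infty$, by dominated convergence. Fix $M$ so large that the right side is nonpositive. Then (15) gives $\partial_e^2A_n\varphi\le n^2D$ in this region.

*Step 4: the region $r<Mr_*$.* The parameters $\delta$ and $M$ are now fixed. Since $\nabla w$ and $\nabla^2w$ are bounded,
$$|w(v')-w(v)|\le CsR,\qquad|\mathbb Ew(v')-w(v)|\le C\min(sR,s^2R^2)\le C(sR)^\alpha .$$
By (16) and (12),
$$P\le Cs^\alpha R^\alpha,\qquad Z\le CR\,(s^2+s\mathbf 1_{\theta\ge\delta}+k^2+|k|s).$$
Hence $\lambda\int(P+Z)\beta_n\le CR^{\alpha+\gamma}\le Cr_*^{\alpha+\gamma}$, and (15) completes the proof. ∎

### 4.3 The size constraint

**Lemma 6.** *For $\varphi\in\mathcal B$ and $h$ as in Proposition 4,*
$$\Lambda\varphi(v)\le n^2\big(W(v)-\varphi(v)\big)+Cm_{p+\gamma}(h)\,r^2 .$$

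*Proof.* We split the integral defining $\Lambda\varphi$ into two regions.

*The region $r_*\ge r$.* As the first velocity moves along $[0,v]$, (12) gives
$$|\lambda_nJ|\le Cr_*^{q+\gamma}(sr_*)^2,\qquad|\nabla_v(\lambda_nJ)|\le Cr_*^{q+\gamma}\,sr_* .$$
The values of $\lambda_nJ$ at $v$ and at $0$ therefore differ by at most
$$Cr\,r_*^{q+\gamma}\min\big((sr_*)^2,sr_*\big)\le Cs^\alpha r\,r_*^{p+\gamma}.$$
This region contributes at most $Cr\,m_{p+\gamma}(h)$.

*The region $r_*<r$.* By (4),
$$|A_n\varphi(0,v_*)|\le Cr_*^{2+q+\gamma}\le Cr^2r_*^{p+\gamma},$$
so only $A_n\varphi(v,v_*)$ remains to be estimated.

Put $\psi=W-\varphi\ge0$. Since collisions conserve energy and $\psi(v')\ge0$,
$$\Delta\varphi\le\psi(v)+\big[\psi(v_*)-\psi(v_*')\big]-\Delta\langle\cdot\rangle^p . \tag{18}$$
The function $\psi$ and its first two derivatives are bounded by $C\langle\cdot\rangle^2$. Use Taylor's formula if $sr\le1$, and $\psi(v_*')\ge0$ otherwise. This gives
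$$\mathbb E\big[\psi(v_*)-\psi(v_*')\big]\le Cr_*^2\min(1,s^2r^2)\le Cs^\alpha r_*^2r^{p-q}.$$

Convexity of $\langle\cdot\rangle^p$ and $\mathbb Ea=-s^2z$ give $-\mathbb E\Delta\langle\cdot\rangle^p\le Cs^2r^p$. By (3), we also have
$$-\Delta\langle\cdot\rangle^p\le-(c^p+s^p-1)r^p+Cr^{p-1}r_* .$$
Here $c^p+s^p-1\ge s^p-s^2\ge\kappa s^2$, because $p<2$ and $s^2\le1/2$. Therefore
$$-\mathbb E\Delta\langle\cdot\rangle^p\le-\kappa s^2r^p+Cr^p\min(s^2,r_*/r).$$
Moreover, $\min(s^2,r_*/r)\le s^\alpha(r_*/r)^{1-\alpha/2}\le s^\alpha r_*^2r^{-q/2}$.

Insert these estimates into (18) and integrate in $\theta$. We get
$$A_n\varphi(v,v_*)\le n^2\psi(v)+\lambda_n(x)\,r^p\big[-\kappa+Cr_*^2r^{-q/2}\big].$$
In this region $\lambda_n(x)\le4\lambda_n(r)$. If $r_*\le r/2$, then also $\lambda_n(x)\ge\lambda_n(r)/4$. Hence
$$\int_{r_*<r}A_n\varphi(v,v_*)\,h(dv_*)\le n^2\psi(v)+\lambda_n(r)\,r^p\big[-\kappa\,h(r_*\le r/2)+C\mathcal Er^{-q/2}\big].$$
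Since $h(r_*\le r/2)\ge1-4\mathcal E/r^2$, the bracket is negative for $r$ above a fixed constant. For the remaining $r$, the last term is at most $C$. ∎

*Proof of Proposition 4.* Put $\Theta=1+C\varepsilon m_{p+\gamma}(h)$. Since $\varepsilon n^2\le1$, $W\ge\langle\cdot\rangle^2$ and $w\ge1$, Lemmas 5 and 6 give
$$\varphi+\varepsilon\Lambda\varphi\le\Theta W,\qquad\partial_e^2(\varphi+\varepsilon\Lambda\varphi)\le\Theta w$$
for every unit vector $e$. Applying this to $-\varphi$ gives the lower bounds. ∎

## 5. Proof of Theorem 1

Lu and Mouhot [12] prove that a weak solution conserving mass, momentum and energy exists for every $f_0\in\mathcal P_2$, provided $0<\gamma\le2$ and $\int\theta^2(1+|\log\theta|)\beta<\infty$. Assumption (B) implies this condition. It remains to prove the stability estimate, which implies uniqueness.

Set
$$\mu_t=f_t-g_t,\qquad h_t=\tfrac12(f_t+g_t),\qquad\mathcal D(t)=\|\mu_t\|_{\mathcal B}.$$
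By weak continuity, energy conservation and (U), $\mathcal D$ is continuous on $[0,\infty)$.

*Admissible test functions.* Let $\varphi\in\mathcal B$, and let $\zeta\in C_c^\infty$ equal $1$ near the origin. By (5), the functions $\varphi\,\zeta(\cdot/j)$ have Hessians bounded by $Cw$, uniformly in $j\geq1$. By (4), their images under $A$ are bounded by $CR^{3+\gamma}$.

Proposition 3 and dominated convergence therefore extend (1) to all $\varphi\in\mathcal B$ on compact subintervals of $(0,\infty)$. The same bound shows that $\mathcal D$ is locally absolutely continuous there.

*Consistency.* For $\varphi\in\mathcal B$, (4) gives
$$|A\varphi-A_n\varphi|\le CR^3\int s^2\big(x^\gamma\beta-\lambda_n(x)\beta_n\big)\,d\theta .$$
Let $\eta_n(t)$ be the integral of the right side against $f_t\otimes f_t+g_t\otimes g_t$. By Proposition 3 and dominated convergence, $\eta_n\in L^1_{\rm loc}((0,\infty))$ and $\eta_n(t)\to0$ for a.e. $t$.

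Fix $n$. By (13) and symmetry, the family $\{A_n\varphi:\varphi\in\mathcal B\}$ is locally equicontinuous on $\mathbb R^{2d}$ and bounded by $Cn^2R^{2+q}$. Third moments are locally bounded for positive times. By (U), the function
$$t\longmapsto\frac12\iint A_n\varphi\,d(f_t\otimes f_t-g_t\otimes g_t)$$
is continuous on $(0,\infty)$, uniformly in $\varphi\in\mathcal B$. Since $A_n\varphi$ is symmetric and $\mu_t$ has zero mass, this function equals $\int\Lambda\varphi\,d\mu_t$, with $\Lambda$ built from $h_t$.

Thus, for fixed $n$ and $t>0$,
$$\int\varphi\,d\mu_{t+\varepsilon}\le\int(\varphi+\varepsilon\Lambda\varphi)\,d\mu_t+\int_t^{t+\varepsilon}\eta_n(u)\,du+o(\varepsilon)\qquad(\varepsilon\downarrow0), \tag{19}$$
uniformly in $\varphi\in\mathcal B$.

*Stability.* For a.e. $t$ we have $m_{3+\gamma}(h_t)<\infty$, so Proposition 4 applies. Taking the supremum over $\varphi$ in (19) and letting $\varepsilon\downarrow0$ gives
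$$\mathcal D'(t)\le Cm_{p+\gamma}(h_t)\,\mathcal D(t)+\eta_n(t)\qquad\text{for a.e. }t>0.$$
The constant does not depend on $n$, so we may let $n\to\infty$. Gronwall's lemma and Proposition 3 give
$$\mathcal D(t)\le\mathcal D(t_0)\exp\Big(C\int_{t_0}^tm_{p+\gamma}(h_u)\,du\Big)\le e^{C(1+t)}\mathcal D(t_0),\qquad0<t_0\le t .$$
Let $t_0\downarrow0$ and use the equivalence of $\|\cdot\|_{\mathcal B}$ and $\|\cdot\|_q$. ∎

## 6. Proof of Theorem 2

We use three results from [7], numbered as in its arXiv version.

* **Theorem 3.** A weak solution exists for each $f_0\in\mathcal P_2(\mathbb R^3)$.
* **Theorem 2(a) and Proposition 6.** Every weak solution conserves energy, has all moments bounded on $[t_0,\infty)$ for each $t_0>0$, and has a finite Gaussian moment at every positive time.
* **Proposition 10.** Let two weak solutions have finite Gaussian moments at time $t_0$. Any coupling $\pi_{t_0}$ of $f_{t_0},g_{t_0}$ extends to couplings $\pi_t$ of $f_t,g_t$ such that
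$$\int\psi\,d(\pi_t-\pi_{t_0})=\int_{t_0}^t\iint\mathcal A\psi\;\pi_u(dv,d\tilde v)\,\pi_u(dv_*,d\tilde v_*)\,du .$$
This holds for all $\psi\in C^2$ whose derivatives of order $0$ to $2$ grow at most polynomially. With $z=v-v_*$ and $\tilde z=\tilde v-\tilde v_*$, the generator is
$$\mathcal A\psi=b(z)\cdot\nabla_v\psi+b(\tilde z)\cdot\nabla_{\tilde v}\psi+\tfrac12\Sigma\Sigma^{\mathsf T}:\nabla^2\psi,\qquad\Sigma=\begin{pmatrix}\sigma(z)\\\sigma(\tilde z)\end{pmatrix}.$$

*Step 1: an integrated moment bound.* The function $\langle v\rangle$ has bounded first and second derivatives, so it is admissible in (2) by truncation. Since $\nabla^2\langle v\rangle\ge\langle v\rangle^{-3}\mathrm{Id}$, the integrand in (2) is then at least
$$|z|^{2+\gamma}\langle v\rangle^{-3}-2|z|^{1+\gamma}.$$
At least half the mass lies in $\{\langle v\rangle^2\le2\mathcal E\}$, and $1+\gamma\le2$. The double integral is therefore at least $\kappa m_{2+\gamma}(f_u)-C$, with constants depending on $\gamma$ and $\mathcal E$. Hence
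$$\int_0^tm_{2+\gamma}(f_u)\,du\le C(1+t). \tag{20}$$

*Step 2: joint monotonicity.* Both $b$ and $\sigma$ are $C^1$. Decompose a vector $\zeta$ into its components parallel and perpendicular to $z$. With $\|\cdot\|$ the Hilbert–Schmidt norm, differentiation gives
$$\begin{aligned}
\zeta\cdot Db(z)\zeta&=-2|z|^\gamma\big(|\zeta_\perp|^2+(1+\gamma)|\zeta_\parallel|^2\big),\\
\|D\sigma(z)\zeta\|^2&=2|z|^\gamma\big(|\zeta_\perp|^2+(1+\gamma/2)^2|\zeta_\parallel|^2\big).
\end{aligned}$$
For $\gamma\le1$ it follows that
$$2\zeta\cdot Db(z)\zeta+\tfrac32\|D\sigma(z)\zeta\|^2\le-|z|^\gamma|\zeta|^2 .$$
Now take $\zeta=z-\tilde z$, and put
$$\delta b=b(z)-b(\tilde z),\qquad\delta\sigma=\sigma(z)-\sigma(\tilde z),\qquad N=\int_0^1|\tilde z+\tau\zeta|^\gamma\,d\tau .$$
Integration along the segment and Jensen's inequality give
$$2\zeta\cdot\delta b+\tfrac32\|\delta\sigma\|^2\le-N|\zeta|^2,\qquad|\delta b|\le4N|\zeta| . \tag{21}$$
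Since $v-\tilde v=\zeta+(v_*-\tilde v_*)$, Young's inequality yields
$$2(v-\tilde v)\cdot\delta b+\tfrac32\|\delta\sigma\|^2\le16N|v_*-\tilde v_*|^2 . \tag{22}$$

*Step 3: the weighted cost.* In this step, constants depend only on $\gamma$. For $0<\varepsilon\le1$, set
$$r^2=1+|v|^2+|\tilde v|^2,\qquad U=|v-\tilde v|^2,\qquad\phi(U)=\frac U{1+\varepsilon U},\qquad\rho=r^2\phi(U).$$
A star denotes evaluation at $(v_*,\tilde v_*)$, and $R=\max(r,r_*)$. We have $0\le\phi'\le1$, $U\phi'\le\phi$ and $\phi''\le0$. Therefore
$$\mathcal A\rho\le\phi\,\mathcal A(r^2)+r^2\phi'\big[2(v-\tilde v)\cdot\delta b+\|\delta\sigma\|^2\big]+4\phi'\,\big(\sigma(z)v+\sigma(\tilde z)\tilde v\big)\cdot\delta\sigma\,(v-\tilde v). \tag{23}$$

For the first term, $\big||z|^\gamma-|v|^\gamma\big|\le|v_*|^\gamma$ and Young's inequality give
$$\mathcal A(r^2)=2|z|^\gamma(|v_*|^2-|v|^2)+2|\tilde z|^\gamma(|\tilde v_*|^2-|\tilde v|^2)\le-\kappa r^{2+\gamma}+Cr_*^{2+\gamma}.$$

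Since $\sigma(z)v=\sigma(z)v_*$, we have
$$|\sigma(z)v|\le|z|^{1+\gamma/2}\min(|v|,|v_*|)\le2|z|^{\gamma/2}|v||v_*|.$$
The last term of (23) is therefore at most
$$\tfrac12r^2\phi'\|\delta\sigma\|^2+CR^\gamma r_*^2\,\phi .$$
The factor $3/2$ in (22) absorbs this extra noise term. As $N\le CR^\gamma$, we get
$$\mathcal A\rho\le-\kappa r^\gamma\rho+Cr_*^{2+\gamma}\rho+Cr^2(r^\gamma+r_*^\gamma)\,U_* .$$
Finally, $U_*=\phi_*(1+\varepsilon U_*)\le\phi_*+2\varepsilon\rho_*$ and $r_*^\gamma\phi_*\le\rho_*$. Hence
$$\mathcal A\rho\le-\kappa r^\gamma\rho+C\varepsilon\,r^2r_*^\gamma\rho_*+C\big(r_*^{2+\gamma}\rho+r^{2+\gamma}\rho_*\big). \tag{24}$$

*Step 4: symmetrization.* Integrate (24) against $\pi_u\otimes\pi_u$ and exchange the partners in the second term. Since $\int r^2\,d\pi_u\le2\mathcal E$, the first two terms contribute at most
$$(-\kappa+2C\varepsilon\mathcal E)\int r^\gamma\rho\,d\pi_u .$$
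Fix $\varepsilon=\varepsilon(\gamma,\mathcal E)$ so that this is nonpositive.

Let $\mathcal T^\varepsilon$ be the optimal transport cost for $\rho$. Start the coupling optimally at a time $t_0>0$. Gronwall's lemma and (20) give
$$\mathcal T^\varepsilon(f_t,g_t)\le e^{C(1+t)}\,\mathcal T^\varepsilon(f_{t_0},g_{t_0}),\qquad C=C(\gamma,\mathcal E).$$

As $t_0\downarrow0$, weak continuity and energy conservation give $f_{t_0}\to f_0$ and $g_{t_0}\to g_0$ in $W_2$. Glue the corresponding $W_2$-optimal couplings to a $\rho$-optimal coupling of $f_0,g_0$. Since $\rho$ is continuous with quadratic growth,
$$\limsup_{t_0\downarrow0}\mathcal T^\varepsilon(f_{t_0},g_{t_0})\le\mathcal T^\varepsilon(f_0,g_0).$$
The comparison $\mathcal T\le\mathcal T^\varepsilon\le\varepsilon^{-1}\mathcal T$ now gives the stability estimate, and with it uniqueness. ∎
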